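# Continuity of Lyapunov exponents over smooth Anosov diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all Lyapunov exponents of the SRB measure of a transitive $C^\infty$ Anosov diffeomorphism depend continuously on the diffeomorphism. The same holds for smooth linear cocycles of any dimension and for equilibrium states of Hölder potentials. No bunching, domination or irreducibility is assumed.

One step uses the Pliss-like lemma of Andersson and Vásquez, which we apply on time scales that grow along a converging sequence of systems. Auxiliary polynomials take the place of invariant holonomies.

## 1. Introduction

This paper concerns the dependence of Lyapunov exponents on the system, when the base dynamics is uniformly hyperbolic. Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism of a closed connected manifold $M$. A *smooth cocycle* over $f$ is a $C^\infty$ automorphism $A$, covering $f$, of a vector bundle of rank $d$. Its exponents with respect to an ergodic measure are denoted by $\lambda_1\ge\dots\ge\lambda_d$.

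Continuity requires some regularity. It fails in the $C^0$ topology [Boc], and also in Hölder topologies [BV, But]. The main positive result assumes *fiber bunching*: the non-conformality of the cocycle must be weaker than the hyperbolicity of the base.

**Theorem 1.1** ([BBB]). *Fix a hyperbolic homeomorphism and a fully supported ergodic measure with local product structure. Then the Lyapunov exponents are continuous on the space of fiber-bunched Hölder $\mathrm{SL}(2,\mathbb R)$-cocycles.*

Avila, Eskin and Viana count the role of fiber bunching among the outstanding open questions of the subject [AEV, §1]. We show that smooth cocycles need neither this condition nor the restriction on the dimension. We first state the case of most interest.

**Theorem A.** *On the space of transitive $C^\infty$ Anosov diffeomorphisms of $M$, every Lyapunov exponent of the SRB measure is continuous in the $C^\infty$ topology.*

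In particular, this applies to the exponents of volume among conservative Anosov diffeomorphisms. Theorem A is a special case of the following.

**Theorem B.** *Let $f_k\to f$ in the $C^\infty$ topology, where $f$ is transitive Anosov. Let $\varphi_k\to\varphi$ uniformly, with bounded Hölder norms for a common exponent. Let $A_k\to A$ in the $C^\infty$ topology, where $A_k$ and $A$ are smooth cocycles over $f_k$ and $f$. Then*
$$\lambda_i(A_k)\to\lambda_i(A),\qquad 1\le i\le d,$$
*the exponents being taken with respect to the equilibrium states of $\varphi_k$ and $\varphi$.*

Hyperbolicity of the base matters here, since smooth cocycles over rotations can be discontinuity points [WY]. We obtain no modulus of continuity, and we do not treat general Axiom A attractors.

Several earlier results are close to ours.

- For independent random matrices, continuity was proved in [FK] under irreducibility, in [BV] for $d=2$, and in [AEV] in general.
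- Over hyperbolic maps, it is known in any dimension at typical fiber-bunched cocycles [DKP].
- For $d=2$, Freijo and Marin [FM] assume one uniform holonomy and non-uniform bunching. Viana and Yang [VY] treat cocycles without invariant sections over expanding maps.
- Continuity of exponents has been deduced from convergence of entropy in [BCS] for surfaces and in [BLT] in higher dimension. We make no use of entropy.

One step of our proof uses a lemma from the work of Andersson and Vásquez on statistical stability [AV]. They observed that, after passing to a high iterate, hyperbolic times have frequency close to one, uniformly for nearby systems. Their tool is the following.

**Lemma A** (Pliss-like lemma, [AV]). *Let $c_1<c_2<c_3$. Let $a_1,\dots,a_N\ge c_1$, and suppose that at most $\kappa N$ of these numbers are smaller than $c_3$. Then at least $\big(1-\kappa\frac{c_3-c_1}{c_3-c_2}\big)N$ indices $i$ satisfy $a_{n+1}+\dots+a_i\ge c_2(i-n)$ for all $0\le n<i$.*

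We use it to show that a rapidly growing vector keeps growing, with probability close to one, on every time scale at which the top exponent has not yet dropped.

Other ideas are also borrowed. Enlarging a slowly growing plane by one vector is the inductive principle of [AEV]. Section 3.1 rests on Yomdin's observation that smooth functions look like polynomials on small scales [Y]. Inequality (4.2) is the elementary step of the avalanche principle [GS]. Section 3.3 uses the auxiliary polynomials of Thue and Siegel as a substitute for Journé's theorem [J], in a way reminiscent of [PS].

The proof goes as follows.

1. Sections pushed along unstable leaves have bounded geometry most of the time, and relations between stable and unstable sections can be interpolated by polynomials (Section 3).
2. A discontinuity singles out a time scale $m$ and a field $F$ of slow planes of maximal dimension. During time $\delta m$, the field $F$ stops being slow with probability $O(\delta)$ (Section 4).
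3. During the same time, a fast vector becomes slow with probability at least $c\delta$ (Section 5.1).
4. Such a vector must enter a plane field $W$ which is smooth along stable leaves and usually equal to $F$ (Section 5.2).
5. When $W$ and $F$ separate, they are still very close (Section 5.3). This makes the probability in step 3 equal to $o(\delta)$, a contradiction.

## 2. Some background

### 2.1. Coding and Gibbs measures

Fix a Markov partition of small diameter for $f$. By structural stability, all $f_k$ with large $k$ are coded by the same mixing subshift $(\Sigma,T)$, and the coding maps converge uniformly. The equilibrium states lift to Gibbs measures, which converge weakly. We drop the index $k$ and write $\mu$ for the $k$-th one. Constants $C,c$ never depend on $k$.

Let $\mathcal F_{\le t}$ and $\mathcal F_{\ge t}$ be the $\sigma$-algebras generated by the coordinates $z_i$ with $i\le t$ and $i\ge t$. A *past* is a sequence $p=(z_i)_{i\le0}$. We use the following standard facts [Bow].

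- **(G1)** The conditional measures $\nu_p$ are defined for every past $p$, and are compatible with conditioning and shifting. Cylinders of length $t$ have $\nu_p$-measure at least $C^{-t}$.
- **(G2)** Given a finite word, the joint law of the symbols before and after it is equivalent to the product of the two marginals, with density in $[C^{-1},C]$. In particular, $\mu(X\cap Y)\le C\mu(X)\mu(Y)$ for $X\in\mathcal F_{\le t}$ and $Y\in\mathcal F_{\ge t}$.
- **(G3)** If $X\in\mathcal F_{\le0}$ and $Y\in\mathcal F_{\ge t}$, then $|\mu(X\cap Y)-\mu(X)\mu(Y)|\le C\theta^t\mu(X)\mu(Y)$, for some $\theta<1$.

### 2.2. Discs and sections

Use an adapted metric. Around each rectangle choose a chart $U^s\times U^u$, a product of small balls much larger than the rectangle, and trivialize the bundle there. The cocycle $A_k$ becomes a matrix function $B$ on $\Sigma$. We write $|\cdot|$ for vector and operator norms, and $|g|_F$ for the norm of a matrix $g$ restricted to a subspace $F$.

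The sequences with past $p$ are coded into one local unstable manifold, the *disc* of $p$, which is a graph over $U^u$. In these coordinates, an inverse branch $\psi$ of length $t$ maps $U^u$ into itself, and
$$|D\psi|\le\theta^t,\qquad |D^r\psi|\le C_r\theta^t,\qquad |D^r(\psi^{-1})|\le C_re^{\Lambda rt}.$$
Here $\Lambda$ is a constant, which we enlarge when convenient. The points of a disc coded by a cylinder of given length contain a ball whose radius is bounded below.

A *$u$-section* is a smooth function $\omega$ on a disc, with values in $\mathbb R^d$, in an exterior power, or in $\mathbb R$ (with the trivial cocycle). Its *push* $\omega_t$ along $z$ is the section $(B^t\omega)\circ\psi$ on the disc of $T^tz$. We write $\omega_t(z)$ for its value at $T^tz$. A *$u$-field* is a measurable family of $u$-sections, one for each past.

Sections and fields along stable discs, called *$s$-sections* and *$s$-fields*, are defined symmetrically and are pulled back. For example, the pullback of the identity matrix by $t$ steps is $B^t$. All statements about $u$-sections have symmetric versions.

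Put $\|\omega\|=\sum_{r\ge0}\sup|D^r\omega|/\Gamma_r$, where $\Gamma_0=1$ and $\Gamma_r$ grows fast. We choose these weights so that the norm is submultiplicative, and so that $B^{\pm1}$ and the coordinate functions have bounded norm on discs. By the chain rule, we may also arrange that
$$\|\omega\circ\psi\|\le2\sum_{r\ge0}\theta^{rt}\sup_{\psi(U^u)}|D^r\omega|/\Gamma_r.$$
Let $J_r(\omega,x)=\max_{i\le r}|D^i\omega(x)|$. Taylor's formula gives, for $x\in\psi(U^u)$,
$$\|\omega\circ\psi\|\le2\|\omega\|,\qquad \|\omega\circ\psi\|\le C_r\big(J_r(\omega,x)+\theta^{rt}\|\omega\|\big).\tag{2.1}$$
Moreover, $\|\omega_t\|\le e^{\Lambda t}\|\omega\|$ and $|\omega_t(z)|\ge e^{-\Lambda t}|\omega(z)|$.

The *geometry* of a section is measured by
$$R(\omega)=\log\big(\|\omega\|/\min|\omega|\big).$$
A section of $j$-planes is represented by a section of decomposable $j$-vectors, and its geometry is that of the representative.

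Our central result is the following.

**Theorem C.** *In the setting of Theorem B, if $\lambda_1(A)>\lambda_2(A)$, then $\lambda_1(A_k)\to\lambda_1(A)$.*

Sections 3 to 5 are devoted to its proof. We omit integer parts throughout.

## 3. Uniform estimates along invariant leaves

### 3.1. Abundance of times with bounded geometry

**Lemma 3.1.** *Given $a>0$, there are $R_0,C,c>0$ such that, for every section $\omega$ over a past $p$ and every $s$,*
$$\nu_p\big\{\|\omega_s\|\ge e^{-as}\|\omega\|\ \text{ and }\ R(\omega_t)>R_0\text{ for all }t\le2s\big\}\le Ce^{-cs}.$$

*Proof.* Fix $r$ large, and then $b$ large. Apply (2.1) with $t=b$ at the center of a ball of coded points. By interpolation, $J_r$ at that point is at most $\theta^{rb}\|\omega\|$ plus a constant times the supremum of $|\omega|$ on the ball. Hence
$$\|\omega_b\|\le\max\big\{e^{-(4a+\Lambda)b}\|\omega\|,\ C\sup|\omega_b|\big\},$$
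where the supremum is over coded points.

Divide $[0,s]$ into blocks of length $b$. If $s$ is large and $\|\omega_s\|\ge e^{-as}\|\omega\|$, the second bound holds at the end of at least half of the blocks. At such a time $t$, there is a coded point where $|\omega_t|\ge\|\omega_t\|/2C$. Pushing along that point for a fixed number $b'$ of steps gives geometry at most a constant $R_0$.

By (G1), this continuation has conditional probability at least $C^{-b'}$. There are at least $cs$ such trials, spaced more than $b'$ apart, and the lemma follows. ∎

**Corollary 3.2.** *Given $C_0,\varepsilon>0$, there are $C,c>0$ with the following properties.*

1. *If $R(\omega)\le C_0$, then $\nu_p\{R(\omega_t)>u\}\le Ce^{-cu}$ for all $t,u$.*
2. *For every $n$ and $\omega$, the set $\{|\omega(z)|\ge e^{-C_0n}\|\omega\|\}$ is contained, up to measure $Ce^{-cn}$, in a set $X$ such that $\nu_p(X\cap\{R(\omega_t)>u\})\le Ce^{-cu}$ for all $t\ge\varepsilon n$ and all $u$.*

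*Proof.* We have $\|\omega_s\|\ge e^{-\Lambda s}|\omega(z)|$. So, by Lemma 3.1, the excursions of $R(\omega_t)$ above $R_0$ have lengths with exponential tails. Since $R$ increases by at most $2\Lambda$ per step, summing over the starting time of the current excursion proves (1).

For (2), take $a=\Lambda+2C_0/\varepsilon$ and $s=\varepsilon n/2$. Let $X$ be the event that $R(\omega_t)\le R_0$ for some $t\le\varepsilon n$, and apply (1) from the first such time. ∎

### 3.2. A Remez inequality for inverse branches

The image of an inverse branch may be thin and curved. Nevertheless, polynomials cannot be very small on a substantial part of it.

**Lemma 3.3.** *Given $D$ and $\varepsilon>0$, there are $C,c>0$ as follows. Let $\psi$ be the inverse branch of length $n$ on the disc of $p$. Let $P\ne0$ be a polynomial of degree at most $D$, and let $\omega=P\circ\psi$. Then*
$$\nu_p\{|\omega|\le e^{-\varepsilon n}\|\omega\|\}\le Ce^{-cn}.$$

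*Proof.* Fix $z$ with past $p$. Regard $\omega=\omega_0$ as the push of $\omega_{-n}=P$ under the trivial cocycle. Let $J_r(t)$ be $J_r(\omega_t,\cdot)$ at the point $T^tz$, and put $G_r(t)=\log(\|\omega_t\|/J_r(t))$. The bounds on $\psi^{-1}$ give
$$J_r(t+s)\ge c_re^{-\Lambda rs}J_r(t).\tag{3.1}$$
For $r\ge D$ we have $G_r(-n)\le C_r$. In particular, $G_D\le C+\Lambda Dn$ on $[-n,0]$.

Fix an integer $Q$ with $\theta^Q\le e^{-3\Lambda}$. We claim that, for $r\ge D$,
$$\max_{[-n,0]}G_{Qr}\le\frac Q{Q+1}\max_{[-n,0]}G_r+C_r.\tag{3.2}$$
By (2.1), there are $b$ and $C^*\ge G_{Qr}(-n)$, depending on $r$, such that $G_{Qr}(t)>C^*$ implies $\|\omega_{t+b}\|\le e^{-2\Lambda rb}\|\omega_t\|$. Given $t$, let $t-s$ be the last time, not later than $t$, at which $G_{Qr}\le C^*$. Then $\|\omega_t\|\le C_re^{-2\Lambda rs}\|\omega_{t-s}\|$. Using (3.1) for $r$ and for $Qr$, we get
$$G_{Qr}(t)\le G_r(t)\le G_r(t-s)-\Lambda rs+C_r,\qquad G_{Qr}(t)\le Q\Lambda rs+C_r.$$
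Adding $Q$ times the first inequality to the second proves (3.2).

Iterating (3.2), we find $r=r(D,\varepsilon)$ with $G_r(0)\le\varepsilon n/3+C$ for every $z$. Put $s=\varepsilon n/(6\Lambda r)$. By (3.1),
$$\|\omega_t\|\ge ce^{-2\varepsilon n/3}\|\omega\|\qquad\text{for }0\le t\le2s.$$
Apply Lemma 3.1 with $a=5\Lambda r$. Outside a set of measure $Ce^{-cn}$, some $t\le2s$ has $R(\omega_t)\le R_0$. Then, for large $n$,
$$|\omega(z)|=|\omega_t(z)|\ge e^{-R_0}\|\omega_t\|>e^{-\varepsilon n}\|\omega\|.\qquad∎$$

### 3.3. Auxiliary polynomials

A *box* of length $l$ is the cylinder defined by a word at the times $0,\dots,l$, or a translate of such a cylinder. Its points are pairs $(p,q)$, where $p$ records the earlier symbols and $q$ the later ones. Fixing $p$ gives a *row*, and fixing $q$ a *column*. Inside a box we use the product of the marginal measures, which by (G2) is comparable to the conditional measure.

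Fix $0<\alpha<1/2$ with $e^{\Lambda\alpha}\theta^{1-2\alpha}\le\theta^{1/2}$. Let $x$ be the $U^s$-coordinate at time $\alpha l$, and $y$ the $U^u$-coordinate at time $(1-\alpha)l$. On a row, $y$ ranges over a set of diameter at most $C\theta^{\alpha l}$, and $x$ is a smooth function of $y$ whose derivatives are bounded by $C_r\theta^{(1-2\alpha)l}$. The symmetric statement holds on columns.

A *row function* is given, on each row, by a function of $y\in U^u$ of norm at most one. If $\omega$ is a $u$-field at time $0$, then $e^{-\Lambda l}\omega_{l/2}/\|\omega\|$ is a row function of size at least $e^{-2\Lambda l-R(\omega)}$. *Column functions* are defined symmetrically, and arise from $s$-fields at time $l$.

Choose a reference row and a reference column. Give polynomials in $y$ the norm $\|P\circ\psi\|$, where $\psi$ is the branch of length $\alpha l$ along the reference row. Do the same for polynomials in $x$. For a polynomial $\zeta(x,y)$ of degree at most $D$ in each variable, let $\|\zeta\|_*$ be its largest coefficient in the product of two Auerbach bases. The bounds on $\psi^{-1}$ and Taylor's formula show that, on the box,
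$$|\partial_x^i\partial_y^j\zeta|\le C_De^{\Lambda\alpha l(i+j)}\|\zeta\|_*.\tag{3.3}$$

**Lemma 3.4.** *Fix $D,N,\varepsilon,c_0$. For large $l$ and $\|\zeta\|_*=1$, the following hold, as do the symmetric statements for columns.*

1. *We have $|\zeta|\ge e^{-\varepsilon l}$ outside a subset of the box of measure $Ce^{-cl}$, where $c=c(D,\varepsilon)>0$.*
2. *On each row, the product of $\zeta$ and a row function is within $e^{-Nl}$ of a polynomial in $y$ of degree at most $D+D_0$, which depends linearly on $\zeta$. Here $D_0$ depends on $N$ but not on $D$.*
3. *If this product is at most $e^{-Nl}$ on a subset of a row of measure $c_0$, then it is at most $e^{-(N-1)l}$ on the whole row.*

*Proof.* By (3.3), evaluating $x$ on the reference column and $y$ on the reference row changes $\zeta$ by at most $C\theta^{l/2}$. Then (1) follows from Lemma 3.3, applied in each variable with a smaller $\varepsilon$.

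For (2), expand $\zeta$ in $x$ around a value $x_0$ taken on the row. By (3.3), the remainder of order $r$ is at most $C_D\theta^{rl/2}$, so an order depending only on $N$ suffices. Next, replace each product of a monomial in $x-x_0$ and the row function by its Taylor polynomial in $y$ of degree $D_0$. Each error is at most $C\theta^{\alpha lD_0}$, and it is multiplied by at most $C_De^{\Lambda\alpha lr}$. So $D_0$ too can be chosen in terms of $N$.

Statement (3) follows from (2) and Lemma 3.3, applied on the given row. ∎

**Lemma 3.5.** *Given $N,N_0,c_0$, there are $D$ and $c_1>0$ such that the following holds for large $l$. Let $v$ be a row function with values in a Euclidean space $V$ of fixed dimension, and let $\Theta$ be a column function with values in linear maps defined on $V$. Suppose that*
$$|v|\ge e^{-N_0l},\qquad|\Theta v|\le e^{-Nl}$$
*on a set $G$ of measure at least $c_0$. Then there is a $V$-valued polynomial $\zeta$ of degree at most $D$ in each variable, with $\|\zeta\|_*=1$, such that*
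$$|\Theta\zeta|\le e^{-(N-N_0-3)l}$$
*on a union of columns of measure at least $c_1$, each of which meets $G$.*

*Proof.* Let $d^s(D)$ and $d^u(D)$ be the dimensions of the spaces of scalar polynomials of degree at most $D$ in $x$ and in $y$. Choose $D$ so large that
$$\dim V\cdot d^s(D)\,d^u(D)>(\dim V-1)\,d^s(D+D_0)\,d^u(D+D_0).\tag{3.4}$$

Pick $I=d^s(D+D_0)$ rows $p_1,\dots,p_I$ independently at random. Evaluate an Auerbach basis of the polynomials in $x$ of degree at most $D+D_0$ at the points where these rows meet the reference column. Apply Lemma 3.3 successively to the leading principal minors of the resulting matrix. With probability tending to one, its determinant is at least $e^{-\varepsilon l}$, where $\varepsilon$ is as small as we like.

In that case Cramer's rule and (3.3) give a sampling property: on every column, such a polynomial is bounded by $e^{l/2}$ times its largest value on the rows $p_i$.

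By Jensen's inequality, the set $Y$ of columns $q$ with $(p_i,q)\in G$ for all $i$ has expected measure at least $c_0^I$. So we may fix rows that have the sampling property and for which $Y$ has measure at least $c_0^I/2$.

On the row $p_i$, some component $v_e$ has size at least $ce^{-N_0l}$ somewhere. By Lemma 3.4(3), it exceeds $e^{-(N_0+2)l}$ outside a set of columns whose measure tends to zero. Remove these columns from $Y$.

For each $i$ and each $b\ne e$, require that the polynomial approximating $\zeta_bv_e-\zeta_ev_b$ on the row $p_i$, given by Lemma 3.4(2), vanish. By (3.4), these linear conditions have a solution with $\|\zeta\|_*=1$.

For $q\in Y$ we obtain $|\Theta\zeta|\le Ce^{-(N-N_0-2)l}$ at every point $(p_i,q)$. Lemma 3.4(2) for columns and the sampling property finish the proof. ∎

We will use Lemma 3.5 together with a consequence of Markov's inequality:

> **(∗)** Suppose that $G^c$ has measure $\varrho$ in a box. The columns in which $G^c$ has measure at most $2\varrho$ form a set of measure at least $1/2$. If $Y$ is a set of such columns with positive measure, then $G$ contains half of $Y$ in every row outside a set of measure $4\varrho$.

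## 4. Hyperbolic times and the critical scale

Multiplying by a scalar, we assume that $\lambda_1(A)=0$ and $\lambda_2(A)=-10\gamma<0$. We take $\Lambda\ge10\gamma$.

Limits in $k$ are taken along a fixed non-principal ultrafilter. The symbols $o(\cdot)$ and $\ll$ refer to this limit. "With high probability" (w.h.p.) means outside a set of measure $o(1)$. A *scale* is a sequence of integers tending to infinity with $k$.

For every scale $n$, uniformly in $p$ and $t\ge0$,
$$\int\log^+|B^n\circ T^t|\,d\nu_p=o(n),\qquad\int\big(\log|{\wedge^2}B^n\circ T^t|+10\gamma n\big)^+d\nu_p=o(n).\tag{4.1}$$
Indeed, for the limit system and a fixed large length $b$, the corresponding integrals are small compared with $b$. Uniform convergence, (G2) and subadditivity then give (4.1).

Call a scale $n$ *good* if $\int\log|B^n|\,d\mu=o(n)$, and *bad* otherwise. By (4.1), $n$ is good exactly when $|B^n|\ge e^{-o(n)}$ w.h.p. Theorem C follows if all scales are good, so **we assume from now on that a bad scale $n_*$ exists**.

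By a diagonal argument, we fix a scale $\ell$ growing so slowly that all scales up to $e^{\ell^2}$ are good. In particular, $\ell\ll\log m$ for every bad scale $m$.

### 4.1. Persistence of growth

For matrices $g,g'$ and unit vectors $u,v$, decomposing $gu$ along $gv$ gives
$$|g'gu|\,|gv|\le|g'gv|\,|gu|+|g'|\,|{\wedge^2}g|.\tag{4.2}$$
In particular, suppose that $|g|\le e^{\gamma\ell}$ and $|{\wedge^2}g|\le e^{-9\gamma\ell}$. Then
$$|gv|\ge e^{-2\gamma\ell}\ \text{ and }\ |g'g|\ge e^{-\gamma\ell}|g'|\quad\Longrightarrow\quad|g'gv|\ge e^{-4\gamma\ell}|g'g|.\tag{4.3}$$

A vector or a plane $F$ is *fast* at $z$ if $|B^\ell(z)|_F\ge e^{-\gamma\ell}$. The following consequence of (4.1) is used several times. Suppose that a vector, or a pulled-back matrix, grows by at least $e^{-o(n)}$ during $n\gg\ell$ steps. Then w.h.p. it grows by at least $e^{-\gamma\ell}$ on all but a fraction $o(1)$ of the blocks of length $\ell$.

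**Lemma 4.1.** *If $N$ is good, so is every scale $n=O(N)$. Consequently, there is a good scale $N'\gg N$.*

*Proof.* For $n\le N$ this follows from subadditivity and (4.1). It remains to treat $3N/2$, and we may assume $N\ge\ell^2$.

Let $u$ be a unit vector realizing $|B^N|$, and put $\Xi_t=B^{3N/2-t}\circ T^t$. W.h.p. there is a time $t\in[N/2,N]$ at which $B^tu$ is fast, $|\Xi_t|\ge e^{-\gamma\ell}|\Xi_{t+\ell}|$, and the block starting at $t$ satisfies the hypotheses of (4.3). By (4.1), both $|B^tu|$ and $|\Xi_t|$ are at least $e^{-o(N)}$. So (4.3) gives $|B^{3N/2}|\ge e^{-o(N)}$.

The last assertion follows by a diagonal argument. ∎

**Proposition 4.2.** *Let $N$ be good. Uniformly in $p$ and in $\ell\le s\le N$, the following holds with $\nu_p$-probability $1-o(1)$. Every unit vector $v$ with $|B^\ell v|\ge e^{-2\gamma\ell}$ satisfies*
$$|B^sv|\ge e^{-4\gamma\ell-o(s)},\qquad|B^{s+\ell}v|\ge e^{-o(\ell)}|B^sv|.$$

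*Proof.* Take a good scale $N'\gg N$ and a unit vector $u$ realizing $|B^{N'}|$. Put $u_t=B^tu$ and $b=\sqrt\ell$. Consider the numbers
$$a_i=b^{-1}\log\big(|u_{ib}|/|u_{(i-1)b}|\big)\ge-\Lambda.$$
Their mean has expectation $o(1)$, and by (4.1) so does the mean of their positive parts. Hence there is $\varepsilon=o(1)$ such that the expected fraction of indices with $a_i<-\varepsilon$ is at most $\varepsilon^2$.

Apply Lemma A to the reversed sequence, with $(c_1,c_2,c_3)=(-\Lambda,-2\varepsilon,-\varepsilon)$. The resulting hyperbolic times have expected frequency $1-O(\varepsilon)$. Since $b\ll\ell$, all but an expected fraction $o(1)$ of the times $t\le N'$ satisfy
$$|u_{t+s}|\ge e^{-o(s)}|u_t|\qquad\text{for all }\ell\le s\le N.$$

Given $s$, we can therefore choose $t$ such that w.h.p. both $t$ and $t+s$ have this property. By invariance of $\mu$, w.h.p. there is a unit vector $u'$ with
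$$|B^su'|\ge e^{-o(s)},\qquad|B^{s+\ell}u'|\ge e^{-o(\ell)}|B^su'|.$$
Apply (4.2) to $g=B^s$, $g'=B^\ell\circ T^s$, the vector $u'$, and a vector realizing $|B^s|$. Together with (4.1) and the same argument for the transposed products, this gives w.h.p.
$$|B^s|\ge e^{-o(s)},\qquad|B^{s+\ell}|\ge e^{-o(\ell)}\max\{|B^s|,|B^s\circ T^\ell|\}.\tag{4.4}$$

The three matrices in (4.4) are $s$-sections. By Corollary 3.2, their geometry is at most $\sqrt\ell$ for all futures outside a set of measure $o(1)$. For these futures, changing the past alters each norm by a factor at most $e^{o(\ell)}$. So (4.4) holds w.h.p. for every $\nu_p$.

Now (4.3), with $g=B^\ell$ and $g'=B^s\circ T^\ell$, gives $|B^{s+\ell}v|\ge e^{-4\gamma\ell-o(s)}$. By (4.1), the first claim follows. Finally, (4.2) gives
$$|B^{s+\ell}|\,|B^sv|\le|B^s|\,|B^{s+\ell}v|+e^{-9\gamma s+o(\ell)}.$$
The last term is negligible compared with the left side, so (4.4) gives the second claim. ∎

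Fix a constant $K$, large in terms of $\theta$ and $\Lambda$. If $R(F)\le\ell$, then
$$F\text{ and }B^\ell\text{ vary by at most }e^{-3\Lambda\ell}\text{ on each cylinder of length }K\ell\text{ of the disc.}\tag{4.5}$$
Let $\eta=o(1)$ be positive and such that $\eta^2$ bounds the exceptional probability in Proposition 4.2 for $s=K\ell$. Call a section over $p$ *settled* if it is fast on a set of $\nu_p$-measure at least $1-\eta$. This property depends only on the past.

**Lemma 4.3.** *If $R(F)\le\ell$, the $\nu_p$-probability that $F$ is fast and $F_{K\ell}$ is not settled is at most $\eta$.*

*Proof.* Let $X$ be the union of the cylinders of length $K\ell$ containing a point where $F$ is fast. By (4.5), $|B^\ell|_F\ge e^{-2\gamma\ell}$ on $X$. By Proposition 4.2, $F_{K\ell}$ is fast on $X$ outside a set of measure $\eta^2$. Condition on $\mathcal F_{\le K\ell}$ and apply Markov's inequality. ∎

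### 4.2. Slow planes of maximal dimension

Let $S_j(n)$ be the supremum, over all pasts $p$ and all sections $F$ of $j$-planes with $R(F)\le\ell$, of the $\nu_p$-probability that none of $F_0,\dots,F_n$ is settled. By Corollary 3.2,
$$S_j(n+n')\le S_j(n)S_j(n')+o(1)\qquad\text{for }n\ge\ell.\tag{4.6}$$
We have $S_0\equiv1$, and $S_d(\ell^2)=o(1)$ by Lemma 4.3.

Let $m_j$ be the first $n\ge\ell^2$ with $S_j(n)\le1/2$, or $n_*$ if that is smaller. Then $m_0$ is bad and $m_d$ is good. **Fix $j$ such that $m=m_j$ is bad and $m_{j+1}$ is good.** By Lemma 4.1, we may also fix a good scale $N$ with $m_{j+1}\ll N\ll m$.

Since $S_j(m-1)>1/2$, inequality (4.6) gives
$$\lim S_j(\delta m)\ge1-C\delta\tag{4.7}$$
for small $\delta>0$, with $C$ independent of $\delta$.

**Lemma 4.4.** *Let $H$ be a section of $(j+1)$-planes with $R(H)\le\ell$. Then w.h.p., uniformly in the past, $H$ contains a unit vector $v$ with*
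$$|B^Nv|\ge e^{-o(N)},\qquad|B^{N+\ell}v|\ge e^{-o(\ell)}|B^Nv|.$$

*Proof.* By (4.6), w.h.p. $H$ becomes settled within $o(N)$ steps. Condition on the past at the first such time and apply Proposition 4.2. ∎

**Proposition 4.5.** *Let $\delta$ be small and $n=\delta m$. There are a $u$-field $F$ of $j$-planes with $R(F)\le\ell$, and an event $\mathcal A$ with $\lim\mu(\mathcal A^c)\le C\delta$, such that:*

1. *uniformly in $0\le t\le n$, w.h.p. on $\mathcal A$ we have $|B^\ell\circ T^t|_{F_t}\le2e^{-\gamma\ell}$;*
2. *w.h.p. on $\mathcal A$ we have $|B^n|\ge e^{-o(n)}$.*

*Proof.* By (4.7), choose a past $p^\circ$ and a section $F^\circ$ over it which, with probability at least $1-C\delta$, is not settled during $(K+2)n$ steps.

Given $z$, let $z^\circ$ agree with $z$ from time $-Kn$ on, and be preceded by $p^\circ$ and a connecting word of fixed length. Up to a shift, the law of $z^\circ$ is at most $C\nu_{p^\circ}$. Let $\mathcal A$ be the event that $F^\circ$ is not settled along $z^\circ$ during those $(K+2)n$ steps.

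On the disc of $z$, define $F$ by the same function of the coordinate in $U^u$ as the push of $F^\circ$ along $z^\circ$ to time $0$. If its geometry exceeds $\ell$, which has probability $o(1)$, use a constant section instead.

The points coded by $z$ and $z^\circ$ lie on the same stable disc, at distance $O(\theta^{Kn})$. So the two pushed planes stay $e^{-n}$-close up to time $n$. Corollary 3.2 and Lemma 4.3 now give (1).

For (2), choose a coordinate vector making a definite angle with $F(z)$, and let $H$ be its span with $F$. By Corollary 3.2, $R(H_t)\le\ell$ w.h.p. for each $t\ge N$. Apply Lemma 4.4 on a block $[t,t+N]$. By (1), w.h.p. on $\mathcal A$ the resulting vector makes an angle at least $e^{-O(\ell)}$ with $F_{t+N}$. Hence the quotient $H/F$ grows by at least $e^{-o(N)}$ on this block.

Growth in the quotient is multiplicative, and an exceptional block costs at most $e^{O(N)}$. Multiplying over the blocks proves (2). ∎

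If $j=0$, we could take $\mathcal A=\Sigma$, and $m$ would be good. Thus $j\ge1$. Moreover, (2) gives $\lim n^{-1}\int\log|B^n|\,d\mu\ge-C\delta$. By subadditivity,
$$\text{every scale }o(m)\text{ is good.}\tag{4.8}$$

## 5. Proof of Theorem C

Since $m$ is bad, there is $0<\beta<\gamma/10$ with $\lim\mu\{|B^m|\le e^{-10\beta m}\}>0$. Fix $\kappa>0$, small in terms of $\beta$ and $\Lambda$, with $1/\kappa$ an integer. For small $\delta$, put
$$n=\delta m,\qquad L=\kappa n.$$
Factors $e^{O(L)}$ below have constants depending only on $\Lambda$ and the dimension, so they are absorbed by the choice of $\kappa$. Constants multiplying $\delta$ or $\sqrt\delta$ are independent of $\delta$.

By (4.8), Proposition 4.2 and a diagonal argument, there is a function $\epsilon(\delta)\to0$ with the following property. Uniformly in $p$ and $\ell\le s\le\delta m$,
$$\nu_p\big\{\text{some fast }v\text{ has }|B^{s+\ell}v|<e^{-\beta\ell/2}|B^sv|\big\}\le\epsilon(\delta)+o(1).\tag{5.1}$$

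### 5.1. A fast vector that becomes slow

**Lemma 5.1.** *There are a $u$-field of vectors $\sigma$, obtained by pushing a constant vector for at most $m$ steps, and events $E\subset X$ such that:*

1. *$\lim\mu(E)\ge c\delta$;*
2. *on $E$, the section $\sigma_0$ is settled and $|\sigma_n|\le e^{-3\beta n}|\sigma_0|$;*
3. *$X\in\mathcal F_{\le3L}$ and $\mu(X\mid\mathcal F_{\le m^{1/4}})\le\epsilon(\delta)+o(1)$.*

*Proof.* By Proposition 4.5 at the scale $L$, with probability at least $c$ we have both $|B^L|\ge e^{-\beta L}$ and $|B^m|\le e^{-10\beta m}$. Then, for some coordinate vector $e$, the function
$$\phi(t)=\log|B^te|+4\beta t$$
satisfies $\phi(L)>0=\phi(0)$ and $\phi(m)\le-6\beta m$.

Let $t$ maximize $\phi$ among the multiples of $L$ in $[0,m]$. For small $\delta$ we have $L\le t\le m-2n$. The growth rate of $e$ is at least $-4\beta$ on $[t-L,t]$, and at most $-4\beta$ on both $[t,t+L]$ and $[t,t+n]$.

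By (4.1), w.h.p. the vector is fast on at least half of the $\ell$-blocks of $[t-L,t]$. It contracts by $e^{-\beta\ell}$ or more on a fraction at least $3\beta/\Lambda$ of the $\ell$-blocks of $[t,t+L]$.

There are $O(1/\delta)$ choices of $(e,t)$. By Fubini's theorem, we can fix $e$, $t$, and times $t_0\in[t-L,t-\sqrt m]$ and $t_1\in[t,t+L]$, so that the following has probability at least $c\delta$: the vector is fast at $t_0$, contracts by $e^{-\beta\ell}$ or more on the block starting at $t_1$, and has growth rate at most $-4\beta$ on $[t,t+n]$.

Move the origin of time to $t_0+K\ell$, and let $\sigma$ be the push of $e$. By Corollary 3.2, Lemma 4.3, Proposition 4.2 and (4.8), w.h.p. on this event $\sigma$ is settled at the times $0$ and $m^{1/4}$, and $R(\sigma_{t_1})\le\ell$. Let $E$ be the event with these conditions added. It satisfies (1) and (2).

Let $X$ be the smallest $\mathcal F_{\le3L}$-measurable set containing $E$. On $X$, the section $\sigma$ is settled at time $m^{1/4}$ and, by (4.5), $|\sigma_{t_1+\ell}|<e^{-\beta\ell/2}|\sigma_{t_1}|$. So (3) follows from (5.1). ∎

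We will show that $\lim\mu(E)=o(\delta)$ as $\delta\to0$.

### 5.2. Slow planes along stable leaves

Let $F$ and $\mathcal A$ be given by Proposition 4.5, and put $\Xi_t=B^{n-t}\circ T^t$. Multiplying the estimates in Proposition 4.5(1) over blocks shows that, w.h.p. on $\mathcal A$,
$$|\Xi_{6L}|_{F_{6L}}\le e^{-8\beta n}.\tag{5.2}$$
By Proposition 4.5(2), (4.1) and Corollary 3.2, there is an event $\mathcal G\in\mathcal F_{\ge5L}$ with $\lim\mu(\mathcal G^c)\le C\delta$ on which $|\Xi_{5L}|\ge e^{-o(n)}$.

Call a field $\omega$ *moderate* at $z$ if $|\omega(z)|\ge e^{-C_0n}\|\omega\|$. Here $C_0$ is any constant independent of $k$, and it may depend on $\delta$.

**Lemma 5.2.** *Let $F'$ and $v$ be $u$-fields of $j$-planes and of vectors at time $6L$, and let $\varepsilon>0$. W.h.p. on $\mathcal G$, at points where both are moderate,*
$$|\Xi_{6L}|_{F'}\le e^{-2\varepsilon n}\ \text{ and }\ |\Xi_{6L}v|\le e^{-2\varepsilon n}|v|\quad\Longrightarrow\quad\angle(v,F')\le e^{-\varepsilon n}.$$

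*Proof.* Where the implication fails, $H=F'+\mathbb Rv$ is moderate and $|\Xi_{6L}|_H\le Ce^{-\varepsilon n}$.

Fix $\varepsilon'>0$, small compared with $\varepsilon/\Lambda$. By Corollary 3.2 and Lemma 4.4, the push of $H$ is w.h.p. fast at any given time $t\in6L+[\varepsilon'n,2\varepsilon'n]$. On $\mathcal G$, we have $|\Xi_t|\ge e^{-\gamma\ell}|\Xi_{t+\ell}|$ on all but a fraction $o(1)$ of the $\ell$-blocks.

So w.h.p. (4.3) applies at some such time $t$, and shows that $\Xi_t$ has norm at least $e^{-o(n)}$ on the push of $H$. Hence $|\Xi_{6L}|_H\ge e^{-2\Lambda\varepsilon'n-o(n)}$, a contradiction. ∎

**Proposition 5.3.** *There are an event $\mathcal G'\subset\mathcal G$ in $\mathcal F_{\ge5L}$, with $\lim\mu(\mathcal G'^c)\le C\delta$, and a field $W$ of $j$-planes with the following properties. It is an $s$-field at time $5L$, and its push is a $u$-field at time $6L$. W.h.p. on $\mathcal G'$ both are moderate, and*
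$$|\Xi_{6L}|_{W_{6L}}\le e^{-3\beta n}.$$

*Proof.* Consider the boxes at the times $[5L,6L]$. Let $G_0$ be the subset of $\mathcal A\cap\mathcal G$ on which (5.2) holds and
$$R(F_{5L})\le\ell,\qquad R(\Xi_{6L})\le\ell,\qquad e^{-L}\le|\Xi_{6L}|\le e^L.$$
Then $\lim\mu(G_0^c)\le C\delta$. Discard the boxes in which the measure $\varrho$ of $G_0^c$ exceeds a small constant. Their total measure is at most $C\delta+o(1)$.

In a remaining box, let $\omega$ be the row function representing $F$, and $\Theta$ the column function representing $\Xi$, both at the middle time. Keep the columns provided by (∗). There is a set $I$ of $j$ coordinates such that $|\omega_I|\ge c|\omega|$ on a subset $G_I$ of $G_0$, lying in these columns, of measure at least $c$.

For $i\in I$, let $v_i$ be the contraction of $\omega$ with the coordinate covectors indexed by $I\setminus\{i\}$. This is a row function with values in
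$$V_i=\operatorname{span}(e_i,\ e_b:b\notin I).$$
It lies in $F$, and has size at least $e^{-O(L)}$ on $G_I$.

Lemma 3.5 gives $V_i$-valued polynomials $\zeta_i$ with
$$|\Theta\zeta_i|\le e^{-8\beta n+O(L)}$$
on sets $Y_i$ of kept columns, of measure at least $c_1$. By Lemma 3.4(1), $|\zeta_i|\ge e^{-L}$ w.h.p.

As the box varies, the $\zeta_i$ define $u$-fields at time $6L$, which are w.h.p. moderate. Apply Lemma 5.2 to these fields and $F$, with $\varepsilon=7\beta/2$. After discarding further boxes of total measure $o(1)$, we obtain
$$|\zeta_i\wedge\omega|\le e^{-7\beta n/2+O(L)}\tag{5.3}$$
on $G_0\cap Y_i$, outside a set of relative measure $o(1)$.

By (∗) and Lemma 3.4(3), inequality (5.3) holds for all $i$ on entire rows, outside a set of rows of measure $4j\varrho+o(1)$. At the points of $G_0$ in those rows,
$$|\Theta\zeta_i|\le e^{-7\beta n/2+O(L)}.$$
By Lemma 3.4(3), this bound extends to every column in which $G_0$ has measure at least $1/2$. These columns have measure at least $1-2\varrho$. Let $\mathcal G'$ be their union over all remaining boxes. It is contained in $\mathcal G$, because each of them meets $G_0$.

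Some point of $G_I$ satisfies (5.3) and $|\zeta_i|\ge e^{-L}$ for every $i$. There $F$ is a graph of bounded slope over the coordinates in $I$, so the $I$-minor of the vectors $\zeta_i$ is at least $ce^{-jL}$. By Lemma 3.4(1), the polynomial $\bigwedge_{i\in I}\zeta_i$ is therefore at least $e^{-O(L)}$ w.h.p.

Let $W$ be the plane it represents, transported by the cocycle. On discarded boxes use constant polynomials. Since $x$ and $y$ are smooth along both families of discs, $W$ has the stated properties. ∎

### 5.3. How the two fields separate

We first randomize the times at which $F$ and $W$ are defined. Adjoin independent variables $h,h'$, uniformly distributed in $\{0,\dots,\sqrt m\}$. Count $h$ as part of every past and $h'$ as part of every future. Translate $F$ and $\mathcal A$ so that $F$ starts at time $-h$. Translate $W$, $\Xi$ and $\mathcal G'$ forward by $h'$. We keep the same names.

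Let $G$ be the event that, for every $t\in[-h,\,9L/2+h']$,
$$\angle(F_t,W_t)\le e^{-\beta n/2},\qquad R(F_t)\le C_1\log m,\qquad R(W_t)\le C_1\log m.$$
The translations change (5.2) only by a factor $e^{O(\sqrt m)}$. Apply Lemma 5.2 to $W$ and to the vector fields spanning $F$, and then apply Corollary 3.2. For $C_1$ large enough, this gives
$$\lim\mu(G^c)\le C\delta.$$
In the same way, by Lemma 5.1(2), w.h.p. on $E\cap\mathcal G'$,
$$\angle(\sigma_t,W_t)\le e^{-\beta n/2}\qquad\text{for }0\le t\le4L.\tag{5.4}$$

Consider the reverse martingale $a_t=\mu(G\mid\mathcal F_{\ge t})$. The next result says that, if $W$ agrees with $F$ for half of the pasts, then it is close to $F$ for almost all of them. This holds even when the set of futures under consideration is very small.

**Proposition 5.4.** *Let $Y_t\in\mathcal F_{\ge t}$, for $0\le t\le4L$, satisfy $\sum_t\mu(Y_t)\le C$ and $a_t\ge1/2$ on $Y_t$. Then there are $\varepsilon_0>0$ and events $Z_t\in\mathcal F_{\le t+\log^2m}$ such that*
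$$\mu(Z_t)\le C\delta+o(1),\qquad\mu(Z_t\cap Y_t)\le C\sqrt\delta\,\mu(Y_t),$$
$$\sum_t\mu\big((Y_t\setminus Z_t)\cap\{\angle(F_t,W_t)>m^{-\varepsilon_0}\}\big)=o(1).$$

*Proof.* For a word $w$ of length $l$, let $\varrho_t(w)$ be the conditional probability of $G^c$ given that $w$ occurs at time $t$. Call that box *depleted* if $\varrho_t(w)>\sqrt\delta$.

*Step 1: depleted boxes are rare.* Let $X_t$ be the indicator that the word of length $l$ at time $t$ has $\varrho_t>\sqrt\delta/2$. Sum over any finite set of times, and put $S=\sum_t\int X_t\,d\mu$. For small $\delta$,
$$\operatorname{Cov}\Big(\sum X_t,\mathbf 1_{G^c}\Big)\ge\sqrt\delta\,S/4.$$
By (G3), $\operatorname{Var}(\sum X_t)\le ClS$. The Cauchy–Schwarz inequality gives
$$S\le Cl/\delta.\tag{5.5}$$

Choose $\varepsilon_0$ so that all words of length $l_0=\varepsilon_0\log m$ have measure at least $m^{-1/4}$. The definition of $G$ is invariant under $(z,h,h')\mapsto(Tz,h+1,h'-1)$. Hence
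$$|\varrho_t(w)-\varrho_{t+1}(w)|\le C/\sqrt m.$$
A depleted box of length $l_0$ would therefore contribute at least $c\sqrt\delta\,m^{1/4}$ to $S$. By (5.5), there is no such box.

*Step 2: choice of boxes.* Put $N_0=2\Lambda+C_1/\varepsilon_0$. In a box of length $l\ge l_0$ starting at time $t$, let $\omega$ and $\omega'$ be the row and column functions representing $F$ and $W$. They have size at least $e^{-N_0l}$ on the rows, respectively columns, that meet $G$.

Fix $N_1$ large in terms of $N_0$. Let $D$ be given by Lemma 3.5 for $N_1$, $N_0$ and $c_0=1/4$. Choose $c_2>0$ so that the exceptional set in Lemma 3.4(1), for this $D$ and $\varepsilon=1$, has measure at most $Ce^{-2c_2l}$.

For $z\in Y_t$, take the first $l\in[l_0,\log^2m]$ such that $Y_t$ has conditional probability at least $e^{-c_2l}$ in the box of $z$ at the times $[t,t+l]$. The points for which there is no such $l$ have measure at most $e^{-c_2\log^2m}=o(1/m)$. For fixed $t$, the selected boxes are disjoint.

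A selected box that is depleted has $l>l_0$. By minimality of $l$ and (G1), the conditional probability of $Y_t$ in it is at most $Cm^{-c_2\varepsilon_0}$. By (5.5), the parts of the sets $Y_t$ lying in depleted boxes have total measure at most
$$C\delta^{-1}m^{-c_2\varepsilon_0}\log^4m=o(1).$$

*Step 3: interpolation.* Fix a selected box that is not depleted, and write $\varrho$ for $\varrho_t(w)$. On $G$ we have $|\omega'\wedge\omega|\le e^{-N_1l}$, since $l\ll n$.

Apply Lemma 3.5 to $v=\omega$ and $\Theta=\omega'\wedge\cdot$, keeping only the columns provided by (∗). We obtain $\zeta$ with $\zeta\wedge\omega'$ small on a set of columns of measure at least $c_1$. Here "small" means at most $e^{-(N_1-CN_0)l}$, where $C$ is an absolute constant that may increase from line to line.

At the points of $G$ in these columns, $\zeta\wedge\omega$ is small. By (∗) and Lemma 3.4(3), it is small on entire rows, outside a set of rows of measure $C\varrho$. We may assume that every other row meets $G$. Let $Z_t$ be the union of the exceptional rows over all these boxes. The two bounds on $Z_t$ follow from (G2), since $\varrho\le\sqrt\delta$ in each box and $\lim\mu(G^c)\le C\delta$.

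Now take a column contained in $Y_t$. Since $a_t\ge1/2$, the set $G\setminus Z_t$ has measure at least $c$ in it, provided $\delta$ is small. On that set $\zeta\wedge\omega'$ is small. By Lemma 3.4(3), it is small on the whole column.

Consequently, at the points of $Y_t\setminus Z_t$ where $|\zeta|\ge e^{-l}$, both $\omega$ and $\omega'$ are almost parallel to $\zeta$. For $N_1$ large, pulling back to time $t$ gives
$$\angle(F_t,W_t)\le e^{-l}\le m^{-\varepsilon_0}.$$

The points where $|\zeta|<e^{-l}$ have conditional probability at most $Ce^{-2c_2l}$. This is at most $Cm^{-c_2\varepsilon_0}$ times the conditional probability of $Y_t$. Summing over boxes and times gives $o(1)$. ∎

### 5.4. Concluding the proof

Let $\mathcal N=\mathcal G'^c\cup\{a_{4L}<1/2\}$. This event belongs to $\mathcal F_{\ge4L}$, and $\lim\mu(\mathcal N)\le C\delta$. By Lemma 5.1(3) and (G2),
$$\lim\mu(E\cap\mathcal N)\le C\delta\,\epsilon(\delta).\tag{5.6}$$

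Put $t_*=2K\ell$. Outside $\mathcal N$, let $\tau$ be the smallest $t\ge t_*$ such that $a_s\ge1/2$ for all $s\in[t,4L]$. Then $\{\tau=t\}\in\mathcal F_{\ge t-1}$.

Let $Y_t$ be the smallest $\mathcal F_{\ge t}$-measurable set containing $\{\tau=t\}$. We have $a_t\ge1/2$ on $Y_t$, and $\mu(Y_t)\le C\mu\{\tau=t\}$. Doob's inequality gives
$$\sum_{t>t_*}\mu(Y_t)\le C\mu(G^c)\le C\delta+o(1).\tag{5.7}$$
So Proposition 5.4 applies to these sets.

Let $V_t$ be the smallest $\mathcal F_{\le t}$-measurable set containing the points where $\sigma_0$ is settled and $\angle(\sigma_t,F_t)\le2m^{-\varepsilon_0}$. We claim that
$$\mu(V_t)\le\epsilon(\delta)+C\delta+o(1),\qquad\mu(V_{t_*})\le C\delta+o(1).\tag{5.8}$$

Indeed, w.h.p. both fields have geometry at most $\ell$ at time $t-K\ell$. Since $\ell\ll\log m$, property (4.5) then shows that their angle at that time is at most $e^{-2\Lambda\ell}$ throughout $V_t$. By Proposition 4.5(1), w.h.p. on $\mathcal A\cap V_t$ the vector $\sigma$ contracts by at least $e^{-\beta\ell}$ on the next block. Now (5.1) gives the first estimate, and Proposition 4.2 gives the second.

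By (5.4) and Proposition 5.4, up to measure $o(1)$,
$$E\setminus\mathcal N\subset\bigcup_{t\ge t_*}Y_t\cap(Z_t\cup V_t).$$
For $t>t_*$, property (G2), together with (5.7) and (5.8), bounds the total measure of these sets by
$$C\delta\big(\sqrt\delta+\epsilon(\delta)\big)+o(1).$$

For $t=t_*$, the event $Z_{t_*}\cup V_{t_*}$ belongs to $\mathcal F_{\le m^{1/4}}$ and has measure at most $C\delta+o(1)$. By Lemma 5.1(3), its intersection with $E$ has measure at most $C\delta\,\epsilon(\delta)+o(1)$.

Adding (5.6), we find
$$\lim\mu(E)\le C\delta\big(\sqrt\delta+\epsilon(\delta)\big).$$
For small $\delta$, this contradicts Lemma 5.1(1).

Thus every scale is good. Choose $n_k\to\infty$ with $n_k^{-1}\int\log|B^{n_k}|\,d\mu$ within $1/k$ of $\lambda_1(A_k)$. We conclude that $\lambda_1(A_k)\to0$ along the ultrafilter. Since the ultrafilter was arbitrary, Theorem C follows. ∎

## 6. Proof of main theorems

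### 6.1. Proof of Theorem B

Write $s_i=\lambda_1+\dots+\lambda_i$, with $s_0=0$. Each $s_i$ is upper semicontinuous, being an infimum of continuous integrals. The sum $s_d$ is continuous, being the integral of the logarithm of the determinant.

If $\lambda_i(A)>\lambda_{i+1}(A)$, the top exponent of $\wedge^iA$ is simple. Theorem C, applied to $\wedge^iA_k$, then gives $s_i(A_k)\to s_i(A)$.

Between two consecutive indices of this kind, with $0$ and $d$ included, the function $i\mapsto s_i(A)$ is affine. Each function $i\mapsto s_i(A_k)$ is concave. Hence $\liminf s_i(A_k)\ge s_i(A)$ for the intermediate indices as well. All the sums converge, and so do their differences $\lambda_i$. ∎

### 6.2. Proof of Theorem A

The SRB measure of $f_k$ is the equilibrium state of $\varphi_k=-\log|\det Df_k|_{E^u_k}|$ [Bow]. If $f_k\to f$ in the $C^\infty$ topology, the unstable bundles converge uniformly and are uniformly Hölder. So the potentials satisfy the hypothesis of Theorem B. Apply that theorem to $A_k=Df_k$. ∎
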